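\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Arg}{\operatorname{Arg}}

\begin{document}

\title{Central limit theorem for eigenvalue counts and sharp rigidity of large random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $A$ be the adjacency matrix of a uniformly random $d$-regular graph on $n$ vertices, with $d\ge3$ fixed. We prove that in the bulk of the spectrum the eigenvalue counting function is asymptotically Gaussian, with the variance $\pi^{-2}\log n$ and the logarithmic correlations of the Gaussian orthogonal ensemble. We obtain central limit theorems for linear statistics of bounded variation, for individual eigenvalues, and for $\log|\det(E-A)|$. We also prove that the largest deviation of the counting function from the Kesten--McKay law on any bulk interval is $(\sqrt2/\pi+o(1))\log n$.
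\end{abstract}

\section{Introduction}\label{s:1}

The adjacency matrix $A$ of a graph with $n$ vertices and bounded mean degree has only $O(n)$ nonzero entries. A central question about such random graphs is how far their eigenvalues $\lambda_1\le\dots\le\lambda_n$ fluctuate like those of a full Gaussian matrix. The natural observables are the linear eigenvalue statistics and the counting function,
\[
\cN_n[\varphi]=\Tr\varphi(A),\qquad \cN_n(E)=\sharp\{k:\lambda_k\le E\}.
\]

For the binomial graph $\mathbf G(n,p/n)$ the law of large numbers for $\cN_n[\varphi]$ can be found in \cite{KSV}. Shcherbina and Tirozzi \cite{ST} proved the central limit theorem for twice differentiable $\varphi$ (see also \cite{BGM}). They stressed that the variance is of order $n$, as for independent variables, whereas it is bounded for the classical ensembles. The order $n$ is produced by the local geometry of the graph: already $\Tr A^2$ is twice the number of edges. It hides the much smaller fluctuations which are characteristic of random matrices.

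For the Gaussian orthogonal ensemble (GOE) these fluctuations are well understood. In the bulk, $\cN_n(E)$ is asymptotically Gaussian with variance $\pi^{-2}\log n$ and logarithmic correlations \cite{DM,CL,Gu,OR}. The logarithm of the modulus of the determinant is asymptotically Gaussian with variance $\log n$. Both facts extend to Wigner matrices \cite{TV,BM}. In accordance with the predictions of \cite{FHK} for logarithmically correlated fields, the largest deviation of the counting function in the bulk is $(\sqrt2/\pi+o(1))\log n$. This was proved for Wigner matrices in \cite{BLZ}; see \cite{ABB,CFLW} for unitary ensembles.

Among graphs of bounded degree, the ensemble in which these laws have a chance to hold is the one whose local geometry does not fluctuate. We fix $d\ge3$, put $K=d-1$, and from now on let $A$ be the adjacency matrix of a uniformly distributed simple $d$-regular graph on $n$ vertices ($nd$ even). By \cite{Mc}, $n^{-1}\cN_n(E)$ converges to the distribution function $F$ with the Kesten--McKay density
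\[
\rho(E)=\frac{d\sqrt{4K-E^2}}{2\pi(d^2-E^2)},\qquad |E|\le2\sqrt K .
\]
GOE behavior of this ensemble was conjectured on numerical grounds in \cite{JMRR}. For analytic test functions the fluctuations of $\cN_n[\varphi]$ are bounded and are governed by the short cycles \cite{DJPP,Jo}. The local Kesten--McKay law was proved in \cite{BHY,HY}. Huang, McKenzie and Yau obtained the rigidity bound $|\cN_n(E)-nF(E)|\le n^{o(1)}$ \cite{HMY1} and edge universality \cite{HMY2}. Recently He, Huang and Wang \cite{HHW} proved that at every fixed bulk energy the rescaled eigenvalue point process converges to the $\mathrm{Sine}_1$ process. Mesoscopic eigenvalue statistics are studied in \cite{Le}.

The fluctuations of $\cN_n(E)$ are of size $\sqrt{\log n}$ and collect equal contributions from all scales between $n^{-1}$ and $1$. They are therefore not determined by the local limit, and they lie below the precision of the rigidity bound. In the present paper we determine these fluctuations and their maximum.

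Fix a compact interval $\cB\subset(-2\sqrt K,2\sqrt K)$ of positive length. Let $\mathcal V$ be the class of left continuous functions $\varphi:\mathbb R\to\mathbb R$ of bounded variation for which the measure $d\varphi$ is carried by $\cB$. Set
\begin{gather*}
\cN_n^\circ[\varphi]=\cN_n[\varphi]-n\int\varphi\,dF,\qquad L_n(x,y)=-\log\big(|x-y|+n^{-1}\big),\\
V_n[\varphi]=\frac1{\pi^2}\iint L_n(x,y)\,d\varphi(x)\,d\varphi(y).
\end{gather*}

\begin{theorem}\label{t:1} Let $d\ge3$ be fixed.

\noindent (i) There is a constant $C=C(d,\cB)$ such that for all $\varphi\in\mathcal V$
\[
\E\{\cN_n^\circ[\varphi]^2\}\le C\iint\big(1+|L_n(x,y)|\big)\,|d\varphi(x)|\,|d\varphi(y)| .
\]
(ii) Let $\varphi_n\in\mathcal V$ have uniformly bounded total variations, and assume that $V_n[\varphi_n]/\log\log n\to\infty$. Then $V_n[\varphi_n]^{-1/2}\cN_n^\circ[\varphi_n]$ converges to a standard Gaussian random variable, in distribution and with its first two moments.
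\end{theorem}

Thus the variance is bounded for Lipschitz $\varphi\in\mathcal V$. For a fixed $\varphi$ with jumps it is asymptotic to $\pi^{-2}\log n$ times the sum of the squared jumps. The number of eigenvalues in a bulk interval of length $n^{-1+a}$, $0<a<1$, is asymptotically Gaussian with the Dyson--Mehta variance $2\pi^{-2}\log n^a$. We state the most important case separately. Denote $\gamma_k=F^{-1}(k/n)$.

\begin{theorem}\label{t:2} Let $E_1,\dots,E_r\in\cB$ depend on $n$ in such a way that $L_n(E_a,E_b)/\log n\to\Sigma_{ab}$. Then the vector
\[
\frac{\pi}{\sqrt{\log n}}\big(\cN_n(E_a)-nF(E_a)\big),\qquad a=1,\dots,r,
\]
converges in distribution to a centered Gaussian vector with covariance $\Sigma$. If $k=k(n)$ and $\gamma_k\in\cB$, then $\pi\rho(\gamma_k)\,n(\lambda_k-\gamma_k)/\sqrt{\log n}$ converges in distribution to a standard Gaussian random variable.
\end{theorem}

The next theorem replaces the factor $n^{o(1)}$ in the bulk rigidity bound by its exact asymptotic value.

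\begin{theorem}\label{t:3} For every fixed $d\ge3$ and for both signs we have, in probability,
\[
\frac1{\log n}\sup_{E\in\cB}\pm\big(\cN_n(E)-nF(E)\big)\to\frac{\sqrt2}{\pi},\qquad
\max_{k:\,\gamma_k\in\cB}\frac{\pi\rho(\gamma_k)\,n|\lambda_k-\gamma_k|}{\log n}\to\sqrt2 .
\]
\end{theorem}

Finally, we consider the modulus of the characteristic polynomial.

\begin{theorem}\label{t:4} For every fixed $E\in(-2\sqrt K,2\sqrt K)$ the random variables
\[
\frac{\log|\det(E-A)|-n\int\log|E-x|\,dF(x)}{\sqrt{\log n}},\qquad
\frac{\pi(\cN_n(E)-nF(E))}{\sqrt{\log n}}
\]
converge jointly in distribution to two independent standard Gaussian random variables.
\end{theorem}

All the limits are those of the GOE. To our knowledge, Theorems \ref{t:2}--\ref{t:4} were not known for any fixed $d$. We do not treat the edges of the spectrum. The proofs of Theorems \ref{t:1}--\ref{t:3} use no local law and no universality result. For Theorem \ref{t:4} we use one consequence of the theorem of \cite{HHW} quoted above: for every fixed bulk energy $E$,
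\begin{equation}\label{gap}
\Prob\big\{\min_k|\lambda_k-E|\le(n\log n)^{-1}\big\}\to0 .
\end{equation}

The method is to build the graph one edge at a time, keeping an infinite tree attached to each of the $M$ half-edges which are still open. At a \emph{real} energy this open graph has an $M\times M$ scattering matrix $S$ whose norm is bounded deterministically. Joining the half-edges $i$ and $j$ multiplies the normalized determinant by $(1-S_{ij})^2-S_{ii}S_{jj}$. Conservation of the current makes the mean of $|S_{ij}|^2$ close to $1/M$, and the sum over $M$ produces $\log n$.

Several ingredients have known antecedents. The factorization is a form of the Ihara--Bass formula \cite{Ba}. Trees attached to a boundary are used in \cite{BHY,HY}, and scattering matrices of graphs with leads in \cite{KS}. Product and martingale representations of determinants of classical ensembles appear in \cite{BHNY,TV}. We follow the process by the differential equation method \cite{Wo}. The lower bound in Theorem \ref{t:3} uses the multiscale second moment method of \cite{Ki,ABB}.

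\medskip

The proof consists of the following steps.

\begin{itemize}
\item Proposition \ref{p:1} gives the exact recursion for $S$ and represents the counting function as a sum of bounded increments.

\item Lemmas \ref{l:1} and \ref{l:2} show that a few functionals of $S$ satisfy a closed system of one-step relations. Lemmas \ref{l:3} and \ref{l:4} solve this system for one and for two energies.

\item Theorems \ref{t:1} and \ref{t:2} then follow from the martingale central limit theorem.

\item For Theorem \ref{t:3} we must show that the last steps contribute $o(\log n)$ with very high probability. This is Lemma \ref{l:5}, in which the steps involving a large diagonal entry of $S$ are postponed. Theorem \ref{t:4} is proved at the end.
\end{itemize}

\section{Proofs}

We write $\ell=\log n$ and $m=nd$, and assume that $n$ is large. Constants $C,c>0$ depend only on $d$ and $\cB$, unless a further dependence is indicated. We denote by $\|\cdot\|$ the operator norm, by $\one$ a vector of ones, and by $x^T$ the transpose without conjugation.

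We use the configuration model. Attach $d$ half-edges to every vertex. When $M$ half-edges are open, choose uniformly an ordered pair $(i,j)$ of distinct open half-edges and join them. Thus time runs through $M=m,m-2,\dots$. We denote by $\E_M$ the conditional expectation over the step $M\to M-2$, and by $\Delta$ the increment in this step. The final graph is simple with probability at least $c$, and it is uniform given that it is simple \cite{Bo}. Hence upper bounds on probabilities and moments may be proved without conditioning.

We will often use Freedman's inequality \cite{Fr} in the following form. For a complex martingale started at $0$ with bounded increments, the probability that its modulus exceeds $C(\sqrt{sv}+s)$ while the sum of the conditional variances is at most $v$ does not exceed $4e^{-s}$.

For $E=2\sqrt K\cos\theta\in\cB$, $0<\theta<\pi$, set $u=K^{-1/2}e^{-\mathrm i\theta}$, so that $E=Ku+u^{-1}$ and $\Im u\le-c$. Consider a partial pairing with $M\ge2$ open half-edges. Let $A_M$ be the adjacency matrix of its edges (a loop counts twice). Let $N$ be the $n\times M$ matrix whose column $a$ is the coordinate vector of the vertex carrying the open half-edge $a$. Define
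\begin{equation}\label{H}
\begin{gathered}
H=H_M=E-A_M-uNN^T-\frac{E-d}{n}\one\one^T,\\
\Gamma=N^TH^{-1}N,\qquad S=(1-u^2)\Gamma-u .
\end{gathered}
\end{equation}
The term $uNN^T$ represents the attached trees. The rank one term is included in order to fix the row sums of $S$. We take all energies to be transcendental. This is no restriction, since our bounds are uniform in the energies, $\cN_n$ is right continuous, and for given $n$ there are finitely many graphs.

For an invertible matrix $H$ with $\Im H\ge0$ let $\Arg H$ be the sum of the arguments, taken in $[0,\pi]$, of its eigenvalues. This is a continuous function, and
\begin{equation}\label{rank}
|\Arg H-\Arg H'|\le\pi\operatorname{rank}(H-H').
\end{equation}
Indeed, $\det(H+r(H'-H)+\mathrm i\varepsilon)$ is a polynomial in $r$ of degree at most $\operatorname{rank}(H-H')$ with no zeros on $[0,1]$. The argument of each linear factor changes by less than $\pi$, and we let $\varepsilon\downarrow0$.

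\begin{proposition}\label{p:1} (i) The matrix $H$ is invertible, $S=S^T$, and
\begin{equation}\label{ward}
S\one=\one,\qquad SS^*=1+\frac{1-|u|^2}{u-\bar u}(S-S^*).
\end{equation}
In particular, $\|S\|\le C_*$ with a constant $C_*\ge1$.

\noindent (ii) Let $M\ge4$, and let $H',S'$ be obtained by joining $i$ and $j$. Put $\delta=(1-S_{ij})^2-S_{ii}S_{jj}$. Then $\det H'/\det H=\delta/(1-u^2)$, and for $a,a'\notin\{i,j\}$
\begin{equation}\label{rec}
\begin{gathered}
S'_{aa'}=S_{aa'}+\sum_{k,l\in\{i,j\}}S_{ak}c_{kl}S_{la'},\\
c_{ii}=\frac{S_{jj}}\delta,\qquad c_{jj}=\frac{S_{ii}}\delta,\qquad c_{ij}=c_{ji}=\frac{1-S_{ij}}\delta .
\end{gathered}
\end{equation}
(iii) The quantity $\eta=\Arg H'-\Arg H+\arg(1-u^2)$ is bounded. If $|S_{ij}|\le1/10$ and $|S_{ii}S_{jj}|\le1/10$, it equals the principal argument of $\delta$.
\end{proposition}

\textit{Proof.} If $H\psi=0$, then $\Im(H\psi,\psi)=0$ gives $N^T\psi=0$, and so $\psi$ is a multiple of $(E-A_M)^{-1}\one$. The coordinates of this vector are nonzero rational functions of $E$ with rational coefficients, so none of them vanishes. Hence $\psi=0$. The resolvent identity gives $\Gamma-\Gamma^*=(u-\bar u)\Gamma\Gamma^*$. This is equivalent to the second relation in (\ref{ward}), and also to the unitarity of $1+(u-\bar u)\Gamma$. Since $A_M\one=d\one-N\one$ and $N^T\one=\one$, we have $H\one=(1-u)N\one$, which gives $S\one=\one$.

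Let the subscript $e$ denote the restriction to $\{i,j\}$, and let $\sigma$ be the $2\times2$ matrix exchanging $i$ and $j$. Then $H'=H+N_e(u-\sigma)N_e^T$ and
\[
1+(u-\sigma)\Gamma_{ee}=\frac{(1-u\sigma)(1-\sigma S_{ee})}{1-u^2},\qquad u-\sigma=-(1-u\sigma)\sigma .
\]
This gives the ratio of the determinants. The Woodbury formula gives (\ref{rec}) with $(c_{kl})=(\sigma-S_{ee})^{-1}$.

The boundedness of $\eta$ follows from (\ref{rank}). Next, $\Gamma_{ee}$ belongs to the convex set of $2\times 2$ matrices $G$ with $\|1+(u-\bar u)G\|\le1$. So does the scalar $u/(1-u^2)$, which corresponds to $S_{ee}=0$. On this set $\det(1+r(u-\sigma)G)\ne0$ for $0\le r<1$. Indeed, a null vector $x$ has the form $x=r(\sigma-u)y$ with $y=Gx$, and
\[
0\ge\|x+(u-\bar u)y\|^2-\|x\|^2=\big((2-r)^2-r^2\big)(\Im u)^2\|y\|^2 .
\]
Hence $\Arg H'-\Arg H$ is the change of the argument of this determinant, with $G=\Gamma_{ee}$, over $0\le r\le1$. For $S_{ee}=0$ the determinant is $(1-(1-r)^2u^2)/(1-u^2)$, and the change is $-\arg(1-u^2)$. Under the assumptions of (iii), $\Re\delta>0$ along the segment from $0$ to $S_{ee}$. The assertion follows by continuity. $\square$

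\medskip

At the initial time $H_m=u^{-1}-u$ up to a matrix of rank one. Correspondingly, up to a bounded matrix of rank one, $S_{aa'}=u$ if $a\ne a'$ belong to the same vertex, and $S_{aa'}=0$ otherwise. Also, $H_2$ differs from $E-A$ by rank at most three, and $\Arg(E-A)=\pi(n-\cN_n(E))$. Integrating the Kesten--McKay formula $\int(z-x)^{-1}dF(x)=u/(1-u^2)$, where $z=Ku+u^{-1}$, we get
\begin{equation}\label{U}
\int\log(E+\mathrm i0-x)\,dF(x)=-\log u-(d/2-1)\log(1-u^2).
\end{equation}
Therefore, if $\eta_M=\eta_M(E)$ is the value of $\eta$ in the step $M\to M-2$, then
\begin{equation}\label{sum}
\pi\big(nF(E)-\cN_n(E)\big)=\sum_{M\ge4}\eta_M(E)+O(1).
\end{equation}
Here and below sums over $M$ run over even values. By Proposition \ref{p:1}(iii), in every step
\begin{equation}\label{eta}
\eta_M=-\Im\big(2S_{ij}+S_{ij}^2+S_{ii}S_{jj}\big)+O\big(|S_{ij}|^3+|S_{ij}S_{ii}S_{jj}|+|S_{ii}S_{jj}|^2\big).
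\end{equation}

To control these increments we introduce
\begin{gather*}
T=\Tr S,\qquad D=\sum_a|S_{aa}|^2,\qquad J=\frac1M\sum_a|(S^2)_{aa}|^2,\\
I_p=\frac1M\sum_{a,a'}|S_{aa'}|^p,\qquad q(S,\widetilde S)=\frac1M\Tr S\widetilde S,\qquad W=M-\Tr S\widetilde S .
\end{gather*}
Here $p\ge4$ is even, and $\widetilde S$ is either $S(E')$ or its complex conjugate, with $E'\in\cB$. In both cases $\widetilde S$ satisfies (\ref{rec}). We put $I=I_4$ and $q=q(S,S)$, and mark the functionals of $\widetilde S$ by a tilde.

Write $\langle h\rangle=M^{-1}\sum_ah_a$. If a matrix $B$ of bounded norm and bounded numbers $h_a,h'_a$ are known at time $M$, then
\begin{equation}\label{av}
\begin{gathered}
\E_M|B_{ij}|^2\le C/M,\qquad \E_M\{B_{ij}h_ih'_j\}=O(1/M),\\
\E_M\{h_ih_j'\}=\langle h\rangle\langle h'\rangle+O(1/M).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:1} The increments of $T$, $MJ$, $MI_p$ and $W$ are bounded. With $\omega=((1+D)/M)^{1/2}$ we have
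\begin{align}
\E_M\Delta T&=\frac2M(q-1)T+O(\omega^2),\qquad \E_M|\Delta T|^2\le C\omega^2,\label{dT}\\
\E_M\Delta I_p&=\frac2M\big(I_p^2-I_p+O_p(\omega)\big),\label{dI}\\
\E_M\Delta J&=\frac2M\big(-2J+O(|q|+I+\omega)\big).\label{dJ}
\end{align}
Moreover, with $w_a=1-(S\widetilde S)_{aa}$,
\begin{equation}\label{dW}
\Delta W=-2w_iw_j+\zeta,\qquad
|\E_M\zeta|+\E_M|\zeta|^2\le\frac{C(1+D+\widetilde D+|T|+|\widetilde T|)}M .
\end{equation}
\end{lemma}

Since $|T|\le\sqrt{MD}$, it follows from (\ref{dW}) that $q(S,\widetilde S)$ also satisfies equation (\ref{dI}), with $\omega+\widetilde\omega$ in place of $\omega$.

\medskip

\textit{Proof.} Extend $S'$ by zero rows and columns $i,j$. Let $\widehat S$ be $S$ with these rows and columns replaced by zero. Let $v_k$ be the $k$-th column of $S$ with the entries $i,j$ replaced by zero. Then $S'=\widehat S+\sum c_{kl}v_kv_l^T$, so $S'-S$ has bounded rank and bounded norm.

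On matrices of bounded norm, $T$, $MJ$, $MI_p$ and $\Tr S\widetilde S$ are Lipschitz with respect to the trace norm. For $MI_p$ this holds because the matrix $R_{aa'}=|S_{aa'}|^{p-2}\overline{S_{aa'}}$ has bounded absolute row and column sums, and hence bounded norm. This proves the first assertion.

Let $b$ be the sum of the moduli of $S_{ii},S_{jj},\widetilde S_{ii},\widetilde S_{jj}$ and of the $(i,j)$ entries of all products of at most three factors $S,\widetilde S$. For (\ref{dT})--(\ref{dJ}) we take $\widetilde S=S$. By (\ref{av}), $\E_Mb^2\le C(1+D+\widetilde D)/M$. Since the increments are bounded, the expansions below need only be checked for small $b$. Then, up to $O(b^2)$,
\[
c_{ii}=S_{jj},\qquad c_{jj}=S_{ii},\qquad c_{ij}=1+S_{ij},\qquad v_k^T\widetilde v_l=(S\widetilde S)_{kl}.
\]
Hence
\[
\Delta T=-S_{ii}-S_{jj}+S_{jj}(S^2)_{ii}+S_{ii}(S^2)_{jj}+2(S^2)_{ij}+O(b^2),
\]
and (\ref{av}) gives (\ref{dT}).

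Put $g_a=(S\widetilde S)_{aa}$. Up to $O(b^2)$, deleting the rows and columns $i,j$ changes $\Tr S\widetilde S$ by $-2g_i-2g_j$, and
\begin{align*}
\sum c_{kl}v_k^T\widetilde Sv_l&=S_{jj}(S\widetilde SS)_{ii}+S_{ii}(S\widetilde SS)_{jj}\\
&\quad+2(S\widetilde SS)_{ij}-2S_{ij}(g_i+g_j),\\
\sum c_{kl}\widetilde c_{k'l'}(v_k^T\widetilde v_{k'})(v_l^T\widetilde v_{l'})&=2(1+S_{ij}+\widetilde S_{ij})g_ig_j .
\end{align*}
The remaining part of $\Tr S'\widetilde S'$ is the first of these sums with $S$ and $\widetilde S$ exchanged. The terms of order zero in $\Delta W$ add up to $-2+2g_i+2g_j-2g_ig_j=-2w_iw_j$. By (\ref{av}), each term of first order has mean $O((1+|T|+|\widetilde T|)/M)$. This proves (\ref{dW}).

In the two remaining computations we may replace $S'$ by $\widehat S+Y$, where $Y=v_iv_j^T+v_jv_i^T$, at the cost $O(b)$. For bounded $x,y\in\mathbb C$,
\[
|x+y|^p=|x|^p+|y|^p+p\,\Re\big(|x|^{p-2}\bar xy\big)+O(|x||y|^2).
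\]
Apply this to $x=\widehat S_{aa'}$, $y=Y_{aa'}$ and sum over $a,a'$. With $P_a=\sum_{a'}|S_{aa'}|^p$, the first term gives $MI_p-2P_i-2P_j+O(b)$. The second gives $2P_iP_j$ with an error
\[
O\Big(b+\sum_a|S_{ai}S_{aj}|\big(|S_{ai}|+|S_{aj}|\big)\Big).
\]
The third gives $2p\,\Re(SRS)_{ij}+O(b)$. Since $\sum_{a'}|S_{aa'}|\le C\sqrt M$, all the errors, as well as the sums of the third and fourth terms, have mean $O(\omega)$. Thus $\E_M\Delta(MI_p)=-4I_p+2I_p^2+O(\omega)$, which is (\ref{dI}).

Finally, let $B=S^2$. For $a\notin\{i,j\}$ the diagonal entries of $(\widehat S+Y)^2$ equal $B_{aa}+h_a$, up to a vector of $\ell^1$ norm $O(b)$, where
\[
h_a=(B_{jj}-1)S_{ai}^2+(B_{ii}-1)S_{aj}^2+2B_{ai}S_{aj}+2B_{aj}S_{ai}.
\]
We have $h_i,h_j=O(b)$ and, by (\ref{av}),
\[
\E_M\sum_a\overline{B_{aa}}h_a=2(q-1)J+O(1/M),\qquad \E_M\sum_a|h_a|^2\le C(I+1/M).
\]
So $\E_M\Delta(MJ)=-2J+4(\Re q-1)J+O(I+\omega)$, which gives (\ref{dJ}). $\square$

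\medskip

For the diagonal of $S$ we need an exponential estimate. We prove it for a slightly more general step, which will be used in Lemma \ref{l:5}. Let $S$ be an $M\times M$ principal submatrix of one of the matrices $S$ in (\ref{H}), with $M\ge4$, and let $0<\kappa\le C_*$. A \emph{$\kappa$-step} chooses a uniform pair $(i,j)$ of its indices. If $|S_{ii}|\le\kappa$ and $|S_{jj}|\le\kappa$, the pair is joined and $S'$ is given by (\ref{rec}). Otherwise the pair is \emph{postponed}: its half-edges remain open, and $S'$ is obtained by deleting the rows and columns $i,j$. For $\kappa=C_*$ this is the ordinary step. Set
\begin{gather*}
\psi(z)=\frac{|z|^2}{1+|z|^2},\qquad \psi_a=\psi(S_{aa}/\kappa),\qquad X=\sum_a\psi_a,\qquad X_0=\sum_a\psi_a(1-\psi_a),\\
\mu=I+J^{1/2}+(X/M)^{1/2}\le C .
\end{gather*}

\begin{lemma}\label{l:2} For every $t\ge1$ a $\kappa$-step satisfies
\[
\E_M\exp\Big\{t\Big(\Delta X+\frac{\psi_i+\psi_j}2\Big)\Big\}\le1-\frac X{3M}+C_t\,\mu\frac{X_0}M+\frac{C_{t,\kappa}}M,
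\]
where $C_t$ does not depend on $\kappa$. The constants are bounded for bounded $t$.
\end{lemma}

\textit{Proof.} Let $\chi_a$ be the indicator of $|S_{aa}|\le\kappa$, and $z_a=\chi_aS_{aa}/\kappa$. Let $g_a$ be the value of $2\bar z(1+|z|^2)^{-2}$ at $z=S_{aa}/\kappa$. Then
\begin{gather*}
\psi(S_{aa}/\kappa+y)=\psi_a+\Re(g_ay)+O(|y|^2),\\
|g_a|^2+|z_a|^2+\chi_a\psi_a\le C\psi_a(1-\psi_a),\qquad |S_{aa}|^2\le C\psi_a .
\end{gather*}
Let $S^\circ$ be the off-diagonal part of $S$ and $Q=S^\circ\operatorname{diag}(g)S^\circ$. Then $\|Q\|\le C$ and $\Tr QQ^*\le CX_0$.

Write $\Delta X=-\psi_i-\psi_j+Z$, and put
\begin{align*}
Z_0&=\chi_i\chi_j\Re\big(z_jQ_{ii}+z_iQ_{jj}+2\kappa^{-1}Q_{ij}\big),\\
\Theta_1&=\chi_i\chi_j\big(\psi_j(|Q_{ii}|^2+P_i)+\psi_i(|Q_{jj}|^2+P_j)+\psi_i\psi_j\big),\\
\Theta_2&=|S_{ij}|^2+|Q_{ij}|^2+\sum_a|S_{ai}S_{aj}|^2,
\end{align*}
where $P_a=\sum_{a'}|S_{aa'}|^4$. The trace norm of $S'-\widehat S$ is bounded, so $|Z|+|Z_0|\le C_\kappa$. We claim that
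\begin{equation}\label{Z}
|Z-Z_0|+Z_0^2\le C\Theta_1+C_\kappa\Theta_2 .
\end{equation}
For a postponed pair $Z=Z_0=0$. Consider a joined pair. If $|S_{ij}|>1/10$, then $\Theta_2\ge c$. If $|S_{ii}S_{jj}|>1/10$, then $\kappa\ge c$ and $\Theta_1\ge c$. In both cases (\ref{Z}) holds. In the remaining case we insert
\[
\frac{S'_{aa}-S_{aa}}\kappa=\frac{z_jS_{ai}^2+z_iS_{aj}^2+2\kappa^{-1}(1-S_{ij})S_{ai}S_{aj}}\delta
\]
into the expansion of $\psi$. We use $|\delta^{-1}-1|^2\le C(|S_{ij}|^2+\psi_i\psi_j)$ and
\[
\sum_{a\ne i,j}g_aS_{ai}^2=Q_{ii}-g_jS_{ij}^2,\qquad\sum_{a\ne i,j}g_aS_{ai}S_{aj}=Q_{ij}.
\]
Then (\ref{Z}) follows from $2xy\le x^2+y^2$.

If $C_\kappa\Theta_2\le1$, then (\ref{Z}) gives $|Z|\le C$. Treating this case and the opposite one separately, we obtain
\[
e^{tZ}\le1+tZ_0+C_t\Theta_1+C_{t,\kappa}\Theta_2 .
\]
Multiply by $h_ih_j$, where $h_a=e^{-t\psi_a/2}\le1-\psi_a/3$, and average. We have
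\[
\E_Mh_ih_j\le1-\frac X{3M},\qquad\E_M\Theta_1\le C\mu\frac{X_0}M,\qquad\E_M\Theta_2\le\frac CM .
\]
By (\ref{av}),
\[
|\E_Mh_ih_jZ_0|\le C(X_0/M)^{1/2}\,\Big|\frac1M\sum_ah_a\chi_aQ_{aa}\Big|+\frac{C_\kappa}M .
\]
Now $\Tr Q=\sum_ag_a((S^2)_{aa}-S_{aa}^2)$ and $0\le1-h_a\chi_a\le C_t\psi_a$. By the Schwarz inequality the last modulus is at most $C_t\mu(X_0/M)^{1/2}$. $\square$

\medskip

The one-step relations are solved with the help of the following deterministic fact.

\begin{proposition}\label{p:2} Let $z_{M-2}=(1+2(a_M-1)/M)z_M+y_M$ for $M\le m_1$. Assume that $|a_M|\le C$, and that $\Re a_M\le1/4$ for $M\le\varepsilon m_1$. Let $\beta_M>0$ satisfy $\beta_L\le C(L/M)^{1/2}\beta_M$ for $L\ge M$. Suppose that $|z_{m_1}|\le\beta_{m_1}$ and $|\sum_{L'<M\le L}y_M|\le\beta_L$ whenever $L/2\le L'\le L$. Then $|z_M|\le C_\varepsilon\beta_M$. The conclusion at time $M$ uses the assumptions only for the preceding steps.
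\end{proposition}

\textit{Proof.} The product of the coefficients between the times $L$ and $M$ has modulus at most $C_\varepsilon(M/L)^{3/4}$. Its total variation in $L$ over a dyadic block obeys the same bound. Solve the recursion and sum by parts in each block $2^kM<L\le2^{k+1}M$. This gives $|z_M|\le C_\varepsilon\sum_k2^{-3k/4}2^{k/2}\beta_M$. $\square$

\medskip

For $1\le s\le100\ell$ put $s_M=s+2\log M$, so that $\sum_Me^{-s_M}\le e^{-s}$. Equation (\ref{dI}) will be compared with the function
\begin{equation}\label{q*}
q^*_M=\frac M{M+\Lambda},\qquad q^*_{M-2}-q^*_M=\frac2M\big((q_M^*)^2-q_M^*\big)+O(M^{-2}).
\end{equation}
For $I$ we take $\Lambda=m(K-1)$. For $q(S,\widetilde S)$ we take $\Lambda=m(e^{\mathrm i\phi}-1)$, where
\[
\phi=\theta-\theta'\ \text{ if }\ \widetilde S=\overline{S(E')},\qquad \phi=\theta+\theta'\ \text{ if }\ \widetilde S=S(E').
\]
With these choices the initial values agree up to $O(1/n)$. For $\Lambda=m(e^{\mathrm i\phi}-1)$ we have $|M+\Lambda|^2=M^2+(1-M/m)|\Lambda|^2$. Hence in all cases $|q_M^*|\le1$ and $|M+\Lambda|\ge c(M+|\Lambda|)$. The modulus of $\Lambda$ is of order $n|E-E'|$ when $\widetilde S=\overline{S(E')}$, and of order $n$ in the other cases.

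\begin{lemma}\label{l:3} There is a constant $C_0$ such that for every $E\in\cB$, with probability at least $1-Ce^{-s}$, for all $M\ge C_0s$
\begin{equation}\label{main}
D+|T|\le Cs_M,\qquad I+J+|q|\le C(M/n)^{1/2}+C(s_M/M)^{1/2}.
\end{equation}
\end{lemma}

\textit{Proof.} We use Lemma \ref{l:2} with $\kappa=C_*$ and $t=1$. Then $X$ is comparable with $D$. Fix $\mu_0\le1/8$ so small that $C_t\mu_0\le1/12$ for $t=1$. For a small $\varepsilon$ let $\tau$ be the first time $M\le\varepsilon m$ at which $\mu>\mu_0$ (and $\tau=2$ if there is none). By Jensen's inequality, for $0<t\le1$,
\[
\E_Me^{t\Delta X}\le\begin{cases}e^{tC(X+1)/M},&M>\varepsilon m,\\ e^{t(C-X/4)/M},&\tau<M\le\varepsilon m.\end{cases}
\]
In the first range put $t_m=1$ and $t_{M-2}=t_M(1-C/M)$. Then $\E e^{t_MX_M}\le C_\varepsilon$ and $t_M\ge c_\varepsilon$. In the second range keep the last value $t$. Considering large and bounded $X_M$ separately, we get
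\[
\E_Me^{tX_{M-2}}\le(1-1/M)e^{tX_M}+C_\varepsilon/M .
\]
Hence $\E\{e^{c_\varepsilon X_M};M\ge\tau\}\le C_\varepsilon$ for all $M$. Outside an event of probability $C_\varepsilon e^{-s}$ we therefore have $D\le C_\varepsilon s_M$ for all $M\ge\tau$.

The increments of $I,q,J$ are $O(1/M)$. So outside another event of probability $Ce^{-s}$ their martingale parts oscillate by at most $C(s_M/M)^{1/2}$ on every block $[M/2,M]$. Apply Proposition \ref{p:2} to $z=I-q^*$ with $a=I+q^*$, and to $z=q-q^*$ with $a=q+q^*$, each with its own $\Lambda$. Since $|q|\le J^{1/2}$ and $|q^*_M|\le CM/n$, we have $\Re a\le1/4$ for $\tau<M\le\varepsilon m$. We obtain, for $M\ge\tau$,
\[
I+|q|\le CM/n+C_\varepsilon(s_M/M)^{1/2}.
\]
Next apply Proposition \ref{p:2} to (\ref{dJ}), with $a=-1$. This gives
\[
J\le C(M/n)^{1/2}+C_\varepsilon(s_M/M)^{1/2}.
\]
In both bounds $C$ does not depend on $\varepsilon$. Thus at time $M=\tau$ we have $\mu\le C\varepsilon^{1/4}+C_\varepsilon(s_M/M)^{1/4}$. If we choose first $\varepsilon$ small and then $C_0$ large, this excludes $\tau\ge C_0s$.

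It remains to bound $T$. By (\ref{dT}), the bound on $D$ and Freedman's inequality, its martingale part oscillates by at most $Cs_M$ on every block, outside an event of probability $Ce^{-s}$. Proposition \ref{p:2} with $a=q$ and $\beta_M=Cs_M$ completes the proof. $\square$

\begin{lemma}\label{l:4} If $C_0$ is large enough, then for every $E,E'\in\cB$, with probability at least $1-Ce^{-s}$,
\[
|q(S,\widetilde S)-q^*_M|\le C\ell^{-2}+C(s_M/M)^{1/2}
\]
for all $M\ge\ell^6$. If $|\Lambda|\ge\ell^6$, the same holds for all $M\ge C_0s$.
\end{lemma}

\textit{Proof.} We stop the process if (\ref{main}) fails at $E$ or at $E'$. Put $\Lambda_+=\max\{|\Lambda|,\ell^6\}$ and $W^*=M(1-q_M^*)$, so that $|W^*|\le|\Lambda|$.

Consider first $M\ge\Lambda_+$, and stop also if $|W-W^*|>\Lambda_+$. By (\ref{dW}),
\[
\E_M\Delta(W-W^*)=-\frac{2(W+W^*)}{M^2}(W-W^*)+O(\ell/M).
\]
We claim that $\E_M|\Delta W|^2\le C\Lambda_+/M$. This is trivial if $|\Lambda|\ge cn$, so let $\widetilde S=\overline{S(E')}$. By (\ref{ward}), $|w_a|$ is at most $C|S_{aa}|$ plus $C$ times the norm of the $a$-th row of $S(E)-S(E')$. Again by (\ref{ward}), the sum of the squares of these norms is $2\Re W+O(|T|+|\widetilde T|)$. So $\sum_a|w_a|^2\le C\Lambda_+$, and the claim follows from (\ref{dW}).

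The total conditional variance is thus at most $C\Lambda_+\ell$. By Freedman's inequality the martingale part of $W$ stays below $C\ell\Lambda_+^{1/2}$ with probability at least $1-4n^{-100}$. Since $\sum_{M\ge\Lambda_+}\Lambda_+/M^2\le C$, Gronwall's inequality gives
\[
|W-W^*|\le C\ell\Lambda_+^{1/2}\le C\Lambda_+\ell^{-2}.
\]
So the second stopping does not occur, and the lemma holds for $M\ge\Lambda_+$.

If $|\Lambda|\ge\ell^6$, we continue from the last of these times (from $m$, if there are none). We use Proposition \ref{p:2} with $z=q(S,\widetilde S)-q^*$, $a=z+2q^*$ and $\beta_M=C\ell^{-2}+C(s_M/M)^{1/2}$. For $M\le c|\Lambda|$ we have $\Re a\le1/4$ as long as $|z|\le1/8$. If $C_0$ is large, the conclusion of the proposition keeps $|z|\le1/8$ by induction. $\square$

\medskip

\textit{Proof of Theorem \ref{t:1}.} Put
\[
r_M=\frac1M\Big(\Big(\frac Mn\Big)^{1/4}+\Big(\frac{s_M}M\Big)^{1/4}+\frac{s_M}{\sqrt M}+\frac{s_M^2}M\Big),\qquad\text{so that}\quad\sum_{M\ge C_0s}r_M\le Cs .
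\]
Assume that (\ref{main}) holds at time $M$. The Schwarz inequality gives
\[
\E_M|S_{ij}|^3\le CI^{1/2}/M,\qquad \E_M|S_{ii}S_{jj}|^2\le CD^2/M^2 .
\]
Hence the remainder in (\ref{eta}) has mean $O(r_M)$. Further,
\begin{gather*}
\E_MS_{ij}=\frac{M-T}{M(M-1)},\qquad\E_MS_{ij}^2=\frac qM+O\Big(\frac{1+D}{M^2}\Big),\\
\E_MS_{ii}S_{jj}=O\Big(\frac{|T|^2+D}{M^2}\Big).
\end{gather*}
The first relation uses $S\one=\one$; note that its main term is real. If (\ref{main}) holds at both $E$ and $E'$, we obtain
\begin{equation}\label{mom}
\begin{gathered}
|\E_M\eta_M|+\E_M|\eta_M|^3\le Cr_M,\\
\E_M\eta_M(E)\eta_M(E')=\frac2M\Re\Big(q\big(S,\overline{S(E')}\big)-q\big(S,S(E')\big)\Big)+O(r_M).
\end{gathered}
\end{equation}

Consider the martingale $\cM(E)=\sum_M(\eta_M-\E_M\eta_M)$, which has bounded increments. The steps with $M<C_0s$ contribute $O(s)$ to every sum below. By (\ref{sum}), (\ref{mom}) and Lemma \ref{l:3}, with probability at least $1-Ce^{-s}$,
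\begin{equation}\label{dec}
\pi\big(nF(E)-\cN_n(E)\big)=\cM(E)+O(s).
\end{equation}
We have $|1-q^*_M|\le C|\Lambda|/M$ and $|q_M^*|\le CM/|\Lambda|$. So Lemma \ref{l:4} shows that, with the same probability bound, the sum of the conditional covariances is
\begin{equation}\label{br}
\langle\cM(E),\cM(E')\rangle=L_n(E,E')+O(s)+O(\log\ell)\,1_{\{|E-E'|\le C\ell^6/n\}} .
\end{equation}
Here $s\in[1,100\ell]$ is arbitrary, and all quantities are $O(n)$ deterministically. Hence the terms $O(s)$ in (\ref{dec}) and (\ref{br}) are bounded in $L^4$, uniformly in the energies.

Now use
\[
\cN_n^\circ[\varphi]=\int\big(nF(E)-\cN_n(E)\big)\,d\varphi(E).
\]
(An arbitrarily small shift to the right makes $d\varphi$-almost all energies transcendental.) Integrating (\ref{dec}) and (\ref{br}) proves (i).

In the setting of (ii), $V_n[\varphi_n]^{-1/2}\cN_n^\circ[\varphi_n]$ differs by $o(1)$ in $L^4$ from the martingale $\pi^{-1}V_n[\varphi_n]^{-1/2}\int\cM\,d\varphi_n$. Its increments tend to zero uniformly, and the sum of its conditional variances tends to $1$ in $L^2$. In particular its fourth moment is bounded, by Rosenthal's inequality. By (\ref{mom}), the steps with $M>n/\ell$ contribute $O(\log\ell/V_n[\varphi_n])=o(1)$ to its variance.

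Let $\mathcal S'$ be the event that these early steps create no loop or multiple edge, and let $\mathcal S\subset\mathcal S'$ be the event that the final graph is simple. The expected number of loops and pairs of parallel edges is bounded, and the edges appear in a uniform order. So $\Prob\{\m S'\setminus\mathcal S\}\le C/\ell$. Conditionally on $\mathcal S'$ the remaining steps still form a martingale whose conditional variances add up to $1+o(1)$ in probability. The martingale central limit theorem \cite[Corollary 3.1]{HH} applies to it. Since $\Prob\{\mathcal S\}\ge c$, the convergence also holds conditionally on $\mathcal S$. The bound on the fourth moment gives the convergence of the first two moments. $\square$

\medskip

\textit{Proof of Theorem \ref{t:2}.} Apply Theorem \ref{t:1}(ii) to linear combinations $\varphi_n$ of the indicators of $(-\infty,E_a]$. If $V_n[\varphi_n]=o(\ell)$, then (\ref{dec}) and (\ref{br}) show instead that $\ell^{-1/2}\cN_n^\circ[\varphi_n]\to0$. This proves the first assertion. For the second take $E=\gamma_k+x\sqrt\ell/(\pi\rho(\gamma_k)n)$. Then $\lambda_k\le E$ if and only if $\cN_n(E)\ge k$, and $nF(E)-k=x\sqrt\ell/\pi+o(1)$. $\square$

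\medskip

The estimates obtained so far bound the contribution of the last steps by $C\ell$ with probability $1-n^{-10}$. For Theorem \ref{t:3} this must be improved to $o(\ell)$.

\begin{lemma}\label{l:5} For every $\varepsilon>0$ and all large $n$, uniformly in $E\in\cB$,
\[
\Prob\Big\{\Big|\sum_{4\le M\le\ell^6}\eta_M\Big|>\varepsilon\ell\Big\}\le n^{-10}.
\]
\end{lemma}

\textit{Proof.} We use Lemma \ref{l:3} with $s=100\ell$, and stop all supermartingales below if (\ref{main}) fails. Let $M_1$ be the largest even number not exceeding $\ell^6$. We show first that for every fixed $\varepsilon'>0$
\begin{equation}\label{start}
\Prob\{D>\varepsilon'\ell\ \text{ at time }M_1\}\le Cn^{-20}.
\end{equation}
Fix a large integer $k$. For $M_1\le M\le kM_1$ we have $\mu=o(1)$ with $\kappa=C_*$. So for bounded $t\ge1$ Lemma \ref{l:2} gives $\E_Me^{t\Delta X}\le\exp\{(C_t-X/4)/M\}$. Put $t_{kM_1}=1$ and $t_{M-2}=t_M+1/(4M)$. Then $e^{t_MX_M}$ is a supermartingale up to a deterministic factor depending on $k$ but bounded in $n$. Its initial value is at most $e^{C\ell}$, and $t_{M_1}\ge c\log k$. This proves (\ref{start}) if $k$ is large.

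Let $\varepsilon<1$ and $t=30/\varepsilon$. We will choose large constants $\alpha$ and $\Omega$, depending only on $t$. Then we set
\[
\kappa_M=\kappa_0\max\{1,(\Omega\ell/M)^\alpha\},\qquad\kappa_0=(\varepsilon/\Omega)^\alpha .
\]
For $\varepsilon\ell\le M\le M_1$ we run a second process. It starts from the same state at time $M_1$ and uses the same pairs $(i,j)$, but makes $\kappa_M$-steps. From now on $S$, $X$ and $\mu$ refer to this process. Let $\Xi$ be the sum of $\psi_i+\psi_j$ over the steps already made. The number of postponed pairs is at most $2\Xi$. We stop when $X+\Xi/2>\varepsilon\ell$. We claim that, with a constant $C_\varepsilon$,
\begin{equation}\label{super}
\exp\Big\{t(X+\Xi/2)-C_\varepsilon\sum_{M<L\le M_1}L^{-1}\Big\}
\end{equation}
is a supermartingale. Here the parameter is changed from $\kappa_{M+2}$ to $\kappa_M$ at the beginning of the step $M\to M-2$.

Let first $M\ge\Omega\ell/2$. The matrices $H$ of the two processes differ by rank at most $4\Xi\le8\ell$. Hence their matrices $S$ differ by $O(\ell)$ in the trace norm, and their values of $I$ and $J$ differ by $O(\ell/M)$. By (\ref{main}), $\mu\le C\Omega^{-1/4}$. If $\Omega$ is large, then $C_t\mu\le1/3$, and the claim follows from Lemma \ref{l:2}.

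Let now $M<\Omega\ell/2$. Since $\kappa\,\partial_\kappa\psi(z/\kappa)=-2\psi(z/\kappa)(1-\psi(z/\kappa))$, the change of the parameter decreases $X$ by at least $c\alpha X_0/M$. If $\alpha$ is large, this compensates the term $C_t\mu X_0/M$ in Lemma \ref{l:2}. In both ranges it is essential that $C_t$ does not depend on $\kappa$. The claim is proved.

By (\ref{start}) we may assume that initially $X\le D/\kappa_0^2\le\varepsilon\ell/2$. The sum in (\ref{super}) is $O(\log\ell)$. So the probability that $X+\Xi/2$ ever exceeds $\varepsilon\ell$ is at most $n^{-15+o(1)}$.

By the definition of $\eta$, the sum in the lemma is telescopic. It does not depend on the order in which the pairs are joined. Join the postponed pairs, and those with $M<\varepsilon\ell$, at the end. They contribute $O(\Xi+\varepsilon\ell)$. By (\ref{eta}), the other pairs contribute
\[
-2\sum\chi_i\chi_j\Im S_{ij}+O\Big(\sum|S_{ij}|^2\Big)+O(\Xi),
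\]
with the sums taken over the steps of the second process. By (\ref{av}),
\[
\E_M\exp\big\{t\big(\pm2\chi_i\chi_j\Im S_{ij}+C|S_{ij}|^2\big)\big\}\le1+C_t/M .
\]
So the modulus of the first two terms exceeds $\varepsilon\ell$ with probability at most $n^{-30+o(1)}$. Altogether the sum in the lemma is $O(\varepsilon\ell)$ with probability at least $1-n^{-10}$, with an implied constant independent of $\varepsilon$. $\square$

\medskip

\textit{Proof of Theorem \ref{t:3}.} Since $\cN_n$ is monotone and $\rho$ is bounded, we may restrict $E$ to a grid of transcendental energies with spacing $1/n$. For the upper bound we enlarge $\cB$ slightly. Let $\mathcal G$ be the event that the conclusions of Lemmas \ref{l:3} and \ref{l:4} hold with $s=100\ell$ for all pairs of grid points. Then $\Prob\{\mathcal G^c\}\le Cn^{-98}$.

Let $t_M,t'_M$ be bounded deterministic real numbers vanishing for $M\le\ell^6$. Put
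\[
Z_M=t_M\eta_M(E)+t'_M\eta_M(E'),\qquad V=\sum_M\frac2M\big(t_M^2+t_M'^{\,2}+2t_Mt'_M\Re q_M^*\big),
\]
where $q_M^*$ corresponds to $\phi=\theta-\theta'$. By (\ref{mom}), on $\mathcal G$ we have
\[
\sum_M\log\E_Me^{Z_M}=V/2+O\Big(\sum\big(r_M+\ell^{-2}M^{-1}\big)\Big),
\]
where the last sum is taken over the support of the coefficients. The partial products of $e^{Z_M}/\E_Me^{Z_M}$ form a martingale with mean one. Hence
\begin{equation}\label{exp}
\E\big\{e^{\sum Z_M};\mathcal G\big\}\le e^{V/2+O(1)} .
\end{equation}
If the coefficients vanish also for $M>n^{1-c}$, then $O(1)$ can be replaced by $o(1)$. If in addition $t_M'=0$ and $|t_M|\le2$, then (\ref{exp}) is an asymptotic equality. Indeed, stop the martingale when one of the bounds defining $\mathcal G$ fails. The stopped martingale has second moment $O(e^V)=O(n^4)$, so its expectation on $\mathcal G^c$ tends to zero.

Taking $t_M=\pm\sqrt2$ and $t'_M=0$, we get
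\[
\Prob\Big\{\Big|\sum_{M>\ell^6}\eta_M\Big|>(\sqrt2+\varepsilon)\ell;\ \mathcal G\Big\}\le Cn^{-1-\sqrt2\varepsilon}.
\]
Together with (\ref{sum}), Lemma \ref{l:5} and the union bound over the grid, this proves the upper bounds.

For the lower bound fix an integer $r\ge3$, a number $0<t<\sqrt2$, and $0<\varepsilon<1/2$ such that $t^2/2+t\varepsilon<1$. Put $v=\ell/r$. For $1\le k\le r-2$ let $Y_k(E)$ be the sum of $\eta_M(E)$ over $n^{1-(k+1)/r}<M\le n^{1-k/r}$. Define
\[
f(E)=1_{\mathcal G}\prod_{k=1}^{r-2}e^{tY_k(E)-t^2v/2}\,1_{\{|Y_k(E)-tv|\le\varepsilon v\}}.
\]
Without the last indicators the mean would be $1+o(1)$. Replacing $t$ by $t\pm\varepsilon$ in the $k$-th block of (\ref{exp}), we see that the $k$-th indicator changes the mean by $O(e^{-\varepsilon^2v/2})$. So $\E f(E)=1+o(1)$.

For a pair $E,E'$ let $k_0$ be the number of indices $k\le r-2$ with $|E-E'|<\ell^2n^{-k/r}$. In the blocks with $k>k_0$ we have $|q_M^*|\le C\ell^{-2}$. Bound each of the first $k_0$ factors of $f(E')$ by $e^{(t^2/2+t\varepsilon)v}$ and omit the other indicators. Then (\ref{exp}) yields
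\[
\E f(E)f(E')\le(1+o(1))\,n^{(t^2/2+t\varepsilon)k_0/r}.
\]
The proportion of pairs with a given $k_0\ge1$ is $O(\ell^2n^{-k_0/r})$. Hence the first two moments of the average of $f$ over the grid tend to $1$. With probability tending to one there is therefore a grid point at which
\[
\sum_kY_k\ge(t-\varepsilon)(1-2/r)\ell .
\]

It remains to bound the sums of $\eta_M$ over $M>n^{1-1/r}$ and over $\ell^6<M\le n^{1/r}$. By (\ref{exp}) with $t_M=\pm2\sqrt r$, each of them exceeds $2\ell/\sqrt r$ in modulus with probability $O_r(n^{-2})$. The steps with $M\le\ell^6$ are covered by Lemma \ref{l:5}. Letting $r\to\infty$, $\varepsilon\to0$ and $t\to\sqrt2$, we obtain the lower bound for $\sup_E\sum\eta_M$. The same argument applies to $-\eta_M$.

The statement about $\lambda_k$ follows by inverting $F$ and applying the first statement to slightly larger and slightly smaller intervals. $\square$

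\medskip

\textit{Proof of Theorem \ref{t:4}.} Let $E$ be an interior point of $\cB$. By (\ref{gap}) we may move $E$ by less than $n^{-3}$ and make it transcendental. Take $s=\ell^{1/10}$, and let $M_0$ be the even number nearest to $s^3$. All estimates below hold with probability tending to one.

First we check that in all steps with $M>M_0$
\begin{equation}\label{reg}
|S_{ij}|\le9/10,\qquad|S_{ii}S_{jj}|\le1/200 .
\end{equation}
By (\ref{main}), the second condition is violated with probability at most $o(1)+C\sum_{M>M_0}s_M^2/M^2=o(1)$. The first is violated at some $M\le\varepsilon n$ with probability at most $C\varepsilon^{1/2}+o(1)$, because $\E_M|S_{ij}|^4\le CI/M$. For $M>\varepsilon n$ and fixed $p$ we use (\ref{dI}). Initially $I_p=K^{1-p/2}+o(1)$, the increments are $O(1/n)$, and $I_p^2-I_p\le0$ for $I_p\le1$. Hence $I_p\le K^{1-p/2}+o(1)$ in this range. The probability of a violation there is thus at most
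\[
C\log(d/\varepsilon)\big(10/(9\sqrt K)\big)^p+o(1).
\]
Letting $p\to\infty$ and then $\varepsilon\to0$ proves (\ref{reg}).

Define $\xi_M=\log|\delta|$ if (\ref{reg}) holds in the step, and $\xi_M=0$ otherwise. Then $\xi_M$ is bounded and satisfies (\ref{eta}) with $\Re$ in place of $\Im$. By (\ref{ward}), $q(S,\bar S)=1+O(|T|/M)$. The computation leading to (\ref{mom}) now gives, up to errors $O(r_M)$,
\[
\E_M\xi_M=-\frac2M,\qquad\E_M\xi_M^2=\E_M\eta_M^2=\frac2M,\qquad\E_M\xi_M\eta_M=0 .
\]
The rank one term in (\ref{H}) changes $\log|\det H_m|$ by $O(1)$, since $H_m\one=d(1-u)\one$. By Proposition \ref{p:1}(ii) and (\ref{U}) we conclude that
\[
\log|\det H_{M_0}|=n\int\log|E-x|\,dF(x)-\ell+\sum_{M>M_0}(\xi_M-\E_M\xi_M)+O(M_0).
\]
The joint central limit theorem for this martingale and $\cM(E)$, conditionally on simplicity, follows as in the proof of Theorem \ref{t:1}. It remains to prove that, conditionally on simplicity,
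\begin{equation}\label{close}
\log|\det(E-A)|=\log|\det H_{M_0}|+\ell+o(\sqrt\ell).
\end{equation}

Let $H$, $N$, $\Gamma$ refer to the time $M_0$. Let $\Pi$ be the permutation matrix of the final pairing of the $M_0$ open half-edges, and put $B=\Pi-u$. Both $B$ and $B^{-1}$ have bounded norm. We have
\[
H=H^0+NBN^T,\qquad H^0=E-A-n^{-1}(E-d)\one\one^T .
\]
The kernel of $H^0$ is spanned by $\one$. Let $G$ be its inverse on $\one^\perp$, extended by zero. Adding a small multiple of $\one\one^T$ to $H^0$ and passing to the limit, we find
\[
|\det H|=\frac{|\det(E-A)|\,|\det B|\,|\det\mathcal R|}{n|E-d|},\qquad
\mathcal R=\begin{pmatrix}B^{-1}+N^TGN&\one\\ \one^T&0\end{pmatrix}.
\]
Theorem \ref{t:3} and (\ref{gap}) give $\Tr|G|\le Cn\ell^2$. Given the final pairing, the last $M_0/2$ edges form a uniform subset of the edges. So the conditional mean of $\Tr N^T|G|N$ is $M_0\Tr|G|/n$, and hence $\|\mathcal R\|\le\ell^3$.

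To bound the inverse, suppose that $\mathcal R(x,\alpha)=(y,0)$, and put $\psi=GNx+\alpha\one$. Then $H^0\psi=Nx$ and $x=B(y-N^T\psi)$. Thus $H\psi=NBy$ and $N^T\psi=\Gamma By$. It follows that $\|x\|\le C\|y\|$ and $|\alpha|\le C\|\mathcal R\|\|y\|$. A general right-hand side is reduced to this case by subtracting from $x$ a multiple of a coordinate vector. Hence $\|\mathcal R^{-1}\|\le C\|\mathcal R\|^2$. Therefore $\log|\det\mathcal R|=O(M_0\log\ell)=o(\sqrt\ell)$, which proves (\ref{close}). $\square$

\end{document}
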